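# Rational curves tangent to positive subsheaves of the tangent bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a subsheaf of the tangent sheaf of a complex projective variety, not assumed integrable. If $E$ is ample on one curve meeting its regular locus, then the orbits of $E$ through very general points of that curve are algebraic. Any number of general points of such an orbit, with general jets, lie on a single rational curve *tangent to $E$*. For subbundles we prove a cone theorem with the optimal length bound. We also characterize projective space by ampleness on tangent curves.

## Introduction

This paper studies how positivity of a subsheaf $E\subset T_X$ produces rational curves which follow the directions of $E$. Campana and Peternell [CP98] proved two theorems about a projective manifold $X$ of dimension $n$:

1. If $T_X$ contains an ample locally free subsheaf of rank at least $n-2$, then $X\simeq\mathbb P_n$.
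2. If $T_X$ is ample on the general member of a free family of curves, then $X$ is rationally generated.

In (1), Andreatta and Wiśniewski [AW01] removed the rank condition, and Liu [Li16] removed local freeness. Ghosh [Gh26] treats exterior powers.

Our main concern is (2). By [GHS03] its conclusion is equivalent to rational connectedness. Bogomolov–McQuillan [BM16] and Kebekus–Solá Conde–Toma [KST07] replaced $T_X$ by a foliation which is regular and ample along a single curve. Campana and Păun [CPa19] only require positive minimal slope for a movable class.

These extensions of (2) need integrability. For an arbitrary $E$ they apply to the foliation generated by $E$, but the resulting curves need not be tangent to $E$.

**Question.** If $E$ is ample on a curve, can one join points by rational curves tangent to $E$?

The answer is yes. For the terminology see sect. 0.

**Theorem (2.1).** *Let $X$ be a projective variety and $E\subset T_X$ a coherent subsheaf which is ample on a curve $C$ meeting its regular locus. Then the orbit of $E$ through a very general point of $C$ is algebraic. General jets of integral curves, of any order and at any number of general points of its closure, are realized by one rational curve tangent to $E$.*

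The curve $C$ need not move or be tangent to $E$, and it may meet the singularities of $X$ and $E$. The case $E=T_X$ contains (2). The theorem also holds under the slope hypothesis of [CPa19]; see (2.4). If $E$ merely has positive degree on $C$, tangent rational curves still exist (1.6).

In sect. 3 we return to the biregular problem.

**Theorem (3.3, 3.4).** *Let $X$ be a projective manifold and $E\subset T_X$ locally free of rank $r$.*

1. *If $E$ is a subbundle, every extremal ray of $\overline{NE}(X)$ on which $\det E$ is positive is spanned by a rational curve $R$ tangent to $E$ with $\det E\cdot R\le r+1$.*
2. *Suppose that $\det E$ is ample and that $E$ is ample on the rational curves tangent to it. If $E$ is a subbundle, or if $r\ge n-1$, then $X\simeq\mathbb P_n$.*

We do not know the last statement for arbitrary subsheaves.

The idea of constructing rational curves from weighted jet spaces is due, for $E=T_X$, to Dong, Gao, Guo, Sun, Wu and Xie [D+26]. Sect. 1 adapts it to the directed jets of Demailly [De11]. The harmonic sum used there goes back to Green and Griffiths [GG80]. For affine lines on logarithmic pairs see Chen and Tseng [CT26].

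The main new step is (2.2). We prolong $E$ along a prescribed jet, and then shrink it until no direction keeping the time variable fixed has positive degree. This forces the rational curve to follow the jet.

## 0. Notations around tangent curves

We work over $\mathbb C$.

**(0.1)** Let $X$ be a projective variety, $T_X=(\Omega_X)^*$, and $E\subset T_X$ coherent of rank $r\ge1$. The *regular locus* $X_0$ is the open set where $X$ is smooth and $E$ is a subbundle. A curve is *tangent to $E$* if it meets $X_0$ and is tangent to $E$ there.

An *$E$-line* is a morphism $\gamma:\mathbb A^1\to X$ whose differential $\gamma^*\Omega_X\to\Omega_{\mathbb A^1}$ factors through $\gamma^*(E^*)$. A nonconstant $E$-line meeting $X_0$ closes up to a rational curve tangent to $E$.

**(0.2)** Throughout, $f:C\to X$ is a morphism from a smooth projective curve whose image meets $X_0$. We put $E_C=f^*E/\text{torsion}$.

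We often pass to finite covers of $C$. *Degrees on a cover are always divided by the degree of the cover.* Thus, after a further cover, a line bundle has invertible subsheaves of any smaller rational degree. We write $K$ for the algebraic closure of $\mathbb C(C)$.

**(0.3)** By Nagano's theorem [Na66], through each $x\in X_0$ passes a maximal connected immersed submanifold of $X_0$ whose tangent spaces are spanned by the iterated brackets of sections of $E$. This is the *orbit* of $x$. For a foliation it is the leaf.

Let $J_q(x)\simeq\mathbb A^{rq}$ be the space of $q$-jets of germs $(\mathbb C,0)\to(X_0,x)$ tangent to $E$. For a subvariety $Y$, these spaces form a bundle $J_q(Y)$ over $Y\cap X_0$.

**(0.4)** We use the following theorem of [BDPP13]. A divisor class on a projective manifold which is not pseudo-effective is negative on the curves of some covering family. By resolution, this also applies to $\mathbb Q$-Cartier classes on projective varieties.

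## 1. Subsheaves of positive degree

**(1.1) Weighted algebras.** Let $V$ be a vector bundle on $C$. An *algebra of type $(V,k)$* is a graded $\mathcal O_C$-algebra $\mathcal A$, locally a polynomial ring on homogeneous generators, such that $\mathcal A_+/\mathcal A_+^2$ consists of one copy of $V^*$ in each weight $1,\dots,k$.

Let $M$ be a line bundle on a cover of $C$. A *jet along $M$* is a graded algebra homomorphism
$$y:\mathcal A\longrightarrow\bigoplus_{m\ge0}M^{-m}$$
over that cover which is nonzero on $\mathcal A_+$. The least positive weight $e$ in which $y\neq0$ is its *order*. In that weight $y$ induces a nonzero map $M^e\to V$, its *leading coefficient*. Trivializing $M$ generically turns $y$ into a $K$-point of $\operatorname{Spec}\mathcal A$.

**(1.2) Systems.** A *system* on $C$ consists of:

- a sheaf $\mathcal O$ of $\mathcal O_C$-algebras with an augmentation $\sigma:\mathcal O\to\mathcal O_C$;
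- a locally free $\mathcal O$-module $\mathcal E$ of finite rank, with a linear map $\mathcal E\to\mathcal Der_{\mathcal O_C}(\mathcal O)$.

Given a local basis $(e_i)$ of $\mathcal E$, form $\mathcal D=\mathcal O[u_{ij}]_{j\ge1}$, with $u_{ij}$ of weight $j$, and the derivation
$$\partial g=\sum_i u_{i1}e_i(g)\quad(g\in\mathcal O),\qquad \partial u_{ij}=u_{i,j+1}.$$
The $u_{i1}$ transform as the dual basis, and $u_{ij}=\partial^{j-1}u_{i1}$. So these algebras glue.

Let $\mathcal D_k$ be the subalgebra generated in weights $\le k$. Then $\mathcal D_k\otimes_{\mathcal O}\mathcal O_C$ has type $(\sigma^*\mathcal E,k)$. Its jets are the *$k$-jets of the system*.

Over $K$, extend a $k$-jet $y$ to $\mathcal D$ by giving arbitrary values to the remaining variables. Then
$$g\longmapsto\bar g(t)=\sum_j y(\partial^jg)\,t^j/j!$$
is a ring homomorphism carrying $\partial$ to $d/dt$.

The curve $f$ defines a system $(\mathcal O_f,\mathcal E_f)$. Here $\mathcal O_f$ is the sheaf of germs of regular functions on $X\times C$ along the graph of $f$. Over $f^{-1}(X_0)$, let $\mathcal E_f$ be the pull-back of $E$. Near each remaining point, take the submodule generated by $r$ local sections of $E$ inducing a basis of $E_C$. It is free, and agrees with the preceding module away from that point.

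Thus $\sigma^*\mathcal E_f=E_C$. Over $K$, the jets of this system are jets of integral curves of $E$ at the generic point of $f(C)$.

A *system over $f$* is a system with an augmented algebra map $\mathcal O_f\to\mathcal O$ and a linear map $\mathcal E\to\mathcal O\otimes\mathcal E_f$ compatible with the actions on $\mathcal O_f$. Its jets induce jets of integral curves of $E$.

Put $h_k=1+\frac12+\dots+\frac1k$.

**1.3 Lemma.** *Let $\mathcal A$ have type $(V,k)$, where $V$ has rank $\rho$ and degree $d$. If $\lambda<dh_k/(\rho k)$, there is a jet along a line bundle of degree $>\lambda$.*

**Proof.** The variety $P=\operatorname{Proj}\mathcal A$ has dimension $N=\rho k$. Let $\xi$ be its tautological $\mathbb Q$-Cartier class and $F$ a fibre over $C$.

The bundle $\mathcal A_m$ has a filtration with quotients
$$S^{m_1}V^*\otimes\dots\otimes S^{m_k}V^*,\qquad \sum jm_j=m. \tag{1}$$
Such a quotient has slope $-(d/\rho)\sum m_j$. As $m\to\infty$, the normalized weighted exponents of the monomials equidistribute in a simplex. So the mean value of $jm_j/m$ tends to $1/k$. Riemann–Roch gives
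$$\frac{\xi^N}{N\,\xi^{N-1}F}=\lim\frac{\mu(\mathcal A_m)}m=-\frac{dh_k}{\rho k}.$$
Hence $(\xi+\lambda F)^N<0$, and $\xi+\lambda F$ is negative on some curve. That curve dominates $C$, because $\xi$ is relatively ample.

On a further cover, lift its generic point to $\operatorname{Spec}\mathcal A$. At each point, consider the minimum of (order of vanishing)/(weight) over the local generators. After ramifying, all these minima are integers. They define a line bundle $M$, of class $-\xi$, along which the lifted point is a jet. Then $\deg M>\lambda$. ∎

**1.4 Lemma.** *Let $\mathcal A$ have type $(V,l)$, and let $\varepsilon>0$ be rational with $l\varepsilon<\mu_{\min}(V)$. Then the jets along line bundles of degree $\varepsilon$ are Zariski dense in $\operatorname{Spec}\mathcal A_K$.*

**Proof.** By (1), $\mu_{\max}(\mathcal A_m)\le-m\mu_{\min}(V)/l$. So $\xi+\varepsilon'F$ is not big for $\varepsilon<\varepsilon'<\mu_{\min}(V)/l$. Since $\xi+cF$ is ample for large $c$, the class $\xi+\varepsilon F$ is not pseudo-effective.

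By (0.4) it is negative on a covering family. As in (1.3), these curves give a dense set of jets along line bundles of degree $>\varepsilon$. Replace each line bundle by a subsheaf of degree $\varepsilon$. ∎

Fix a very ample divisor $H$ on $X$.

**1.5 Proposition.** *There is a constant $b=b(X,E,H)$ with the following property. Let $(\mathcal O,\mathcal E)$ be a system over $f$, with $V=\sigma^*\mathcal E$ of rank $\rho$. Let $V'\subset V$ have rank $\rho$ and degree $d>0$. Put*
$$\lambda_k=\frac{dh_k}{2(\rho+1)k},$$
*and take $k$ so large that $k\lambda_k>b\,H\cdot C$. Then there are a $k$-jet along a line bundle $M$ with $\deg M>\lambda_k$, and an $E$-line $\gamma$ over $K$, such that:*

*(a) the leading coefficient takes values in $V'$;*

*(b) the induced $k$-jet on $X$ is that of $\gamma$ at $0$;*

*(c) $\gamma$ avoids every closed subset of $X$ disjoint from $f(C)$;*

*(d) if $R$ is the cycle of $\gamma$, then $f_*[C]-(\deg M)[R]$ is effective. In particular $H\cdot R\le H\cdot C/\lambda_k$.*

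**Proof.** Let $x_i$ be the homogeneous coordinates. Choose finitely many sections $p_\nu\in H^0(E^*(b_\nu))$, with $b_\nu>0$, which generate $E^*$. Include among them the images $p_{ij}$ of $x_idx_j-x_jdx_i$.

Choose homogeneous equations for $X$, and homogeneous relations $\sum G_\nu(x)p_\nu=0$ presenting $E^*$. Let $b\ge2$ bound their degrees, where $p_\nu$ has degree $b_\nu$.

*Step 1: the jet.* Let $\mathcal G$ be the invertible $\mathcal O$-module induced by $H\boxtimes f^*H^{-1}$. As $\sigma^*\mathcal G=\mathcal O_C$, the algebra $\widehat{\mathcal O}=\bigoplus_{m\in\mathbb Z}\mathcal G^m$ is augmented. Locally it is $\mathcal O[w^{\pm1}]$.

Lifts of the $e_i$, together with $w\,\partial/\partial w$, define a system on $\widehat{\mathcal O}$. Its bundle $\widehat V$ is an extension of $V$ by $\mathcal O_C$. The preimage $\widehat V'$ of $V'$ has rank $\rho+1$ and degree $d$.

Near each of the finitely many points where $V'\ne V$, write the $k$-jet algebra as $\operatorname{Sym}(\bigoplus_{j\le k}\widehat V^*)$ and enlarge it to $\operatorname{Sym}(\bigoplus_{j\le k}\widehat V'^*)$. The result has type $(\widehat V',k)$.

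Lemma 1.3 gives a jet along some $M$ with $\deg M>\lambda_k$. Its leading coefficient cannot take values in $\mathcal O_C$, since $\deg M>0$. So it induces a jet of $(\mathcal O,\mathcal E)$ satisfying (a).

*Step 2: the jet is polynomial.* Put $D=H\cdot C/\deg M$, so that $bD<k$.

For $j\le k$, the coefficient of $t^j$ in $\bar x_i$ is a global section of $f^*H\otimes M^{-j}$. It vanishes if $j>D$. For $j<k$, the coefficient of $t^j$ in $\bar p_\nu$ is a section of $f^*H^{b_\nu}\otimes M^{-j-1}$. Truncating these series therefore gives polynomials $s_i$ and $v_\nu$ of degrees at most $D$ and $b_\nu D$.

Substitute $(s,v)$ into one of the chosen equations or relations. The result has degree at most $bD<k$ and vanishes modulo $t^k$, so it is zero. For the same reason,
$$s_is_j'-s_js_i'=v_{ij}.$$
Thus $s$ defines a rational map from the total space of $M$ to $X$. It is regular near the zero section $C_0$ and restricts there to $f$. Wherever $s\ne0$, the $v_\nu$ give the factorization required in (0.1).

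*Step 3: the fibres.* Compactify $M$ by a section $C_\infty$. If $\delta$ is the degree of the cover, then
$$C_0\equiv C_\infty+\delta(\deg M)F. \tag{2}$$
Hence every curve other than $C_\infty$ meets $C_0$.

Let $Z\subset X$ be closed and disjoint from $f(C)$. The locus in $M$ where $s$ lies in the affine cone over $Z$, origin included, is closed and misses $C_0$. So it is finite. The generic fibre is therefore an $E$-line satisfying (b) and (c). Resolving the rational map and pushing (2) forward gives (d). ∎

We shall use that tangency persists in limits. Indeed, on a smooth fibred surface, a regular $1$-form which vanishes on the general fibre vanishes on every component of every fibre.

**1.6 Theorem.** *If $\deg E_C>0$, then through every point of $f(C)\cap X_0$ passes a rational curve tangent to $E$.*

**Proof.** Apply (1.5) to $(\mathcal O_f,\mathcal E_f)$, with $V'=E_C$. The jet is nonzero, so $\gamma$ is nonconstant. This gives the curve through a general point of $f(C)$. For the other points, take a suitable component of the image of the corresponding fibre of the resolved surface. ∎

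## 2. Subsheaves which are ample on a curve

The goal of this section is the following result.

**2.1 Theorem.** *Suppose that $E_C$ is ample. Let $Z\subset X$ be closed and disjoint from $f(C)$. For all but countably many $c\in C$:*

*(a) The orbit of $x=f(c)$ has the same dimension as its Zariski closure $Y$.*

*(b) Let $m\ge1$, $q\ge0$, and let $t_1,\dots,t_m\in\mathbb A^1$ be distinct. A general point of $J_q(Y)^m$ consists of the $q$-jets at $t_1,\dots,t_m$ of an $E$-line $\mathbb A^1\to Y\setminus Z$.*

We first realize one jet up to a ramified change of parameter. Say that $x\in X_0$ has *property $(P_l)$* if there is a constant $D$ as follows. For general $y\in J_l(x)$ there are an $E$-line $\gamma$ in $X\setminus Z$ of degree $\le D$, and a polynomial $a(t)$ of vanishing order $e$ at $0$, with $1\le e\le D$, such that
$$\gamma(t)\equiv y(a(t))\pmod{t^{(l+1)e}}. \tag{3}$$

For fixed $D$, the set of pairs $(x,y)$ admitting such $\gamma$ and $a$ is constructible. Indeed, $a$ can be truncated, and $\gamma$ is described by polynomials $(s,v)$ of bounded degree as in (1.5).

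**2.2 Proposition.** *Suppose that $E_C$ is ample, and let $l\ge1$. Then $f(c)$ has property $(P_l)$ for general $c$.*

**Proof.** Fix a rational $\varepsilon$ with $0<l\varepsilon<\mu_{\min}(E_C)$. Let $y$ be an $l$-jet of $(\mathcal O_f,\mathcal E_f)$ along a line bundle $L$ of degree $\varepsilon$. By (1.4) such jets are dense. By constructibility, it suffices to solve (3) over $K$ with a bound independent of $y$. Replace $C$ by the cover carrying $L$.

*Step 1: prolongation.* Let $\mathcal D,\partial$ belong to $(\mathcal O_f,\mathcal E_f)$, and put
$$\widetilde{\mathcal O}=\bigoplus_{i,j\ge0}(\mathcal D_l)_i\otimes L^{i-j}.$$
Locally this is $\mathcal D_l[a]$, where $a$ is a fibre coordinate on $L$. Augment it by $y$ and $a\mapsto0$.

Let $\widetilde{\mathcal E}$ consist of the $\mathcal O_C$-derivations $\eta$ satisfying
$$\eta(g)=\eta(a)\,\partial g\qquad(g\in\mathcal D_{l-1}). \tag{4}$$
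This condition is independent of the trivialization of $L$. A local basis of $\widetilde{\mathcal E}$ is
$$\frac{\partial}{\partial a}+\sum_i u_{i1}e_i+\sum_{i,\ j<l}u_{i,j+1}\frac{\partial}{\partial u_{ij}},\qquad\frac{\partial}{\partial u_{1l}},\dots,\frac{\partial}{\partial u_{rl}}.$$
The map $\eta\mapsto\eta(a)\sum u_{i1}e_i$ makes this a system over $f$. Its bundle $V$ fits into an exact sequence
$$0\to N\to V\xrightarrow{\ da\ }L\to0,\qquad N=E_C\otimes L^{-l}.$$

*Step 2: shrinking.* We have $\mu_{\min}(N)>0$. Apply (1.4) to the algebra of type $(N^{\oplus r},1)$. On a cover, this gives an injection $B^{\oplus r}\to N$ with $B$ a line bundle of positive degree. Shrink $B$ to degree zero, and call the image $N'$.

Near the points where $N'\ne N$, choose a splitting $V=N\oplus L$ and replace $V$ by $N'\oplus L$. We obtain $V'\subset V$ with
$$0\to N'\to V'\to L\to0.$$
Thus $\deg V'=\varepsilon$, and no line bundle of positive degree maps nontrivially to $N'$, even on a cover.

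*Step 3: the curve follows $y$.* Apply (1.5) to $V'$, with $k$ so large that also $k\lambda_k>(l+1)\varepsilon$. This $k$ is independent of $y$. Hence so is the bound on the degree of $\gamma$.

Let $e$ be the order of the resulting jet. By Step 2, the composite $M^e\to V'\to L$ is nonzero. Consequently $\bar a(t)$ has order exactly $e$. Moreover $e\deg M\le\varepsilon$, so $(l+1)e<k$.

Let $g\in\mathcal O_f$. Since the jet has order $e$,
$$\overline{\partial^lg}\equiv y(\partial^lg)\pmod{t^e}.$$
By (4),
$$\frac d{dt}\overline{\partial^jg}=\bar a'\cdot\overline{\partial^{j+1}g}\qquad(j<l).$$
Integrating $l$ times gives
$$\bar g\equiv\sum_{j=0}^l y(\partial^jg)\frac{\bar a^j}{j!}\pmod{t^{(l+1)e}}.$$
Together with (1.5)(b), this is (3). ∎

To pass from one jet to many points we use a standard argument of control theory; compare [Kr74].

Let $O$ be the germ of the orbit at $x$, of dimension $\kappa$. Choose coordinates $z_1,\dots,z_\kappa$ on $O$ and a frame $(e_i)$ of $E|_O$ with $e_i(z_j)=\delta_{ij}$ for $i,j\le r$. The coordinates of a $q$-jet are then its position and the first $q$ derivatives of $z_1,\dots,z_r$.

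For a vector $u(\tau)$ of polynomials, let $y_u$ solve
$$y_u'=\sum u_i\,e_i(y_u),\qquad y_u(0)=x.$$
Let $\Phi_\tau(u)\in J_q(O)^m$ consist of its $q$-jets at $\tau/m,2\tau/m,\dots,\tau$. The coordinates of $\Phi_\tau(u)$ are power series in $\tau$ whose coefficients are polynomials in the coefficients of $u$.

**2.3 Lemma.** *Some Jacobian minor of $\Phi_\tau$ of size $m(\kappa+rq)$, taken with respect to coefficients of $u$, is a nonzero power series.*

**Proof.** From any point of $O$, a suitable composite of flows
$$\exp(c_\kappa e_{i_\kappa})\circ\dots\circ\exp(c_1e_{i_1})$$
has rank $\kappa$ in the $c_j$, at arbitrarily small values of the $c_j$. To see this, add one flow at a time. If the rank stopped growing below $\kappa$, all $e_i$ would be tangent to a submanifold of smaller dimension. Their brackets would be tangent to it too, which is impossible.

For the moment allow smooth controls $u:[0,1]\to\mathbb C^r$. On each interval $((i-1)/m,i/m)$ in turn, realize such a composite by $\kappa$ bump functions with consecutive supports. Near each point $i/m$, add $rq$ variations which move the $(q-1)$-jet of $u$ there independently. On the resulting finite-dimensional space of controls, the Jacobian of $\Phi_1$ is block triangular and invertible at the chosen control.

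This persists when the finitely many functions involved are approximated in $C^q$ by polynomials. So for some polynomial $u$, a minor is nonzero at $\tau=1$. That minor is analytic in $\tau\in[0,1]$, hence has a nonzero expansion at $0$. ∎

**Proof of (2.1).** By (2.2) we may assume that $x$ has $(P_l)$ for every $l$. Fix $m$ and $q$, and let $\nu$ be the order of the minor in (2.3). Choose $l>\nu+q$ so large that the variables of differentiation are coordinates on $J_l(x)$.

There is a smooth irreducible variety $W$, parametrizing triples $(\gamma,a,y)$ as in (3) with fixed $e$, which dominates $J_l(x)$. Choose a holomorphic section $y\mapsto(\gamma_y,a_y,y)$ over a small open set.

Put $\tau=a_y(t)$. Then $t$ is a convergent series in $\tau^{1/e}$, and
$$\gamma_y(t(\tau))=y(\tau)+O(\tau^{l+1}),$$
holomorphically in $y$. For small $t$, the point $\gamma_y(t)$ lies in $O$.

The $q$-jets of this Puiseux series at $\tau/m,\dots,\tau$ differ from $\Phi_\tau$ by $O(\tau^{l+1-q})$. Their Jacobian minor therefore has the same coefficient of $\tau^\nu$, which is nonzero for general $y$. So for small $\tau>0$, these tuples of jets fill a nonempty open subset of $J_q(O)^m$.

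Take first $m=1$ and $q=0$. The evaluation map $W\times\mathbb A^1\to X$ sends a nonempty analytic open set into $O$, and it has rank $\kappa$ somewhere. The closure of its image thus has dimension $\kappa$. It contains an open part of the orbit, hence the whole orbit. This proves (a).

For general $m,q$, compose $\gamma_y$ with a polynomial of degree $<m(q+1)$ whose $q$-jet at $t_i$ is that of $t(\tau)$ at $i\tau/m$. This gives $E$-lines in $Y\setminus Z$ of bounded degree realizing the open set above. The tuples realized by all such $E$-lines form a constructible subset of the irreducible variety $J_q(Y)^m$, and this subset is dense. This proves (b). ∎

**2.4 Corollary.** *Let $X$ be a projective manifold and $E\subset T_X$ a subsheaf with $\mu_{\alpha,\min}(E)>0$ for some movable class $\alpha$. Then the conclusions of (2.1), with $Z=\emptyset$, hold for very general $x\in X$.*

**Proof.** Choose a resolution $\pi:X'\to X$ on which $E'=\pi^*E/\text{torsion}$ is locally free. Let $P$ be the bundle of lines in $E'^{\oplus r}$.

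Suppose that $\mathcal O_P(1)$ is pseudo-effective. Then $\mathcal O_P(1)+\varepsilon\pi^*H$ is big for every rational $\varepsilon>0$. So for some $m>0$ the sheaf
$$\big(S^m(E^{*\oplus r})\big)^{**}\otimes H^{\varepsilon m}$$
has a nonzero section. But reflexive tensor products of $\alpha$-semistable sheaves are $\alpha$-semistable [GKP16]. The maximal slope of this sheaf is therefore negative when $\varepsilon H\cdot\alpha<\mu_{\alpha,\min}(E)$, a contradiction.

By (0.4), $P$ is covered by curves on which $L=\mathcal O_P(-1)$ has positive degree. On a general one, $L^{\oplus r}\to E_C$ is injective, so $E_C$ is ample.

For each $l$, the set of points with $(P_l)$ is a countable union of constructible sets. If none were dense, we could choose one of these curves through a point outside all their closures, contradicting (2.2). So a very general point has every $(P_l)$, which is all that the proof of (2.1) used. ∎

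**2.5 Remarks.**

(1) Nefness does not suffice in (2.1), as abelian varieties show.

(2) One cannot require $E$ to be ample on the rational curves obtained. Let $X$ be the blow-up of $\mathbb P_2$ at a point, with exceptional curve $S$, and put $E=T_{X/\mathbb P_1}(-2S)$. Then $E$ has degree $1$ on a general line. It has degree $0$ on the fibres, which are the only curves tangent to it.

## 3. The cone of curves and projective space

Now $X$ is a projective manifold of dimension $n$. In (3.1)–(3.3), $E$ is a subbundle of rank $r$, with quotient $\theta:T_X\to Q$. Let $\mathcal H_x$ be the scheme of maps $\gamma:\mathbb P_1\to X$ with $\gamma(0)=x$ and $\theta(d\gamma)=0$.

**3.1 Lemma.** *For $\gamma\in\mathcal H_x$ there is a subspace $A\subset H^0(\gamma^*Q^*)$, evaluating injectively at every point, such that*
$$\dim_\gamma\mathcal H_x\ge\deg\gamma^*E+n-r-\dim A.$$

**Proof.** Linearizing $\theta(d\gamma)=0$ gives a differential operator
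$$\nabla:\gamma^*T_X(-0)\to\gamma^*Q\otimes\Omega_{\mathbb P_1},\qquad\nabla(g\xi)=g\nabla\xi+\theta(\xi)\,dg.$$
The tangent space of $\mathcal H_x$ is $\mathbb H^0$ of this two-term complex.

Obstructions lie in $\mathbb H^1$. Indeed, for local liftings $\gamma_i$ across a small extension, the differences $\gamma_i-\gamma_j$ and the forms $\theta(d\gamma_i)$ make up a hypercocycle. It is a coboundary exactly when a tangent lifting exists.

The Euler characteristic of the complex is $\deg\gamma^*E+n-r$. So the inequality holds with $A=(\mathbb H^2)^*\subset H^0(\gamma^*Q^*)$.

For $p\in A$, the operator $\xi\mapsto p(\nabla\xi)-d(p(\theta\xi))$ is $\mathcal O$-linear and induces zero on $H^1$. By Serre duality it vanishes. This is a regular linear differential equation for $p$, so $p$ is determined by its value at any point. ∎

**3.2 Lemma.** *A rational curve $R$ through $x$, tangent to $E$ and with $\det E\cdot R\ge r+2$, deforms to a non-integral cycle of tangent rational curves passing through $x$.*

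**Proof.** Let $\gamma$ be general in a component of $\mathcal H_x$ containing the normalization of $R$. For $p\in A$ and a tangent vector $\xi$ at $\gamma$, the regular function $p(\theta\xi)$ vanishes at $0$, hence everywhere. So evaluation at $\infty$ has rank at most $n-\dim A$.

By (3.1), its fibres have dimension at least $\det E\cdot R-r\ge2$. Mori's bend and break with two fixed points [Ko96, II.5] gives the degeneration. Its components are tangent to $E$, as noted before (1.6). ∎

**3.3 Theorem.** *There are rational curves $R_i$ tangent to $E$, with $0<\det E\cdot R_i\le r+1$, such that*
$$\overline{NE}(X)=\overline{NE}(X)_{\det E\le0}+\sum_i\mathbb R_+[R_i].$$
*The rays $\mathbb R_+[R_i]$ are locally discrete in the half-space $\det E>0$.*

**Proof.** Let $z$ span an extremal ray, with $H\cdot z=1$ and $\det E\cdot z>0$. Then $z=\lim[C_j]/(H\cdot C_j)$ for suitable irreducible curves $C_j$.

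For large $j$, Proposition 1.5 applies to all $C_j$ with the same $k$. It gives a constant $c>0$ and nonzero tangent rational cycles $R_j$ with
$$[C_j]/(H\cdot C_j)-c[R_j]\in\overline{NE}(X).$$
The $R_j$ have bounded degree, so a subsequence has constant class $[R]$. Then $z-c[R]\in\overline{NE}(X)$, and $[R]$ lies on the ray.

A tangent rational curve of least degree on the ray has $\det E$-degree at most $r+1$, by (3.2). Finally, $\det E\cdot R_i>\varepsilon H\cdot R_i$ implies $H\cdot R_i<(r+1)/\varepsilon$. This gives discreteness. ∎

The bound $r+1$ is attained by the relative tangent bundle of a $\mathbb P_r$-bundle.

**3.4 Theorem.** *Let $E\subset T_X$ be locally free of rank $r$, with $\det E$ ample. Suppose that $E$ is ample on every rational curve tangent to $E$. If $E$ is a subbundle, or if $r\ge n-1$, then $X\simeq\mathbb P_n$.*

A dominating component of the space of rational curves is called *minimal* if its members through a general point form a proper family. We use three known results.

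- **(A)** [ADK08, 2.7] If $E$ is ample on the general member of a minimal family, then over a dense open set the rational quotient for that family is a projective space bundle $X^\circ\to Y^\circ$, and $E\subset T_{X^\circ/Y^\circ}$.
- **(B)** [ADK08, 3.1] Let $X'\to B$ be a surjection from a normal projective variety to a smooth curve. Let $\Delta$ be an effective divisor with $(X',\Delta)$ log canonical over the generic point. Then $-(K_{X'/B}+\Delta)$ is not ample.
- **(C)** [Hö07, 2.11] A regular foliation on a projective manifold with a compact rationally connected leaf is the relative tangent bundle of a smooth morphism.

**Proof.** *Case 1: $E$ is a subbundle.* On a tangent rational curve, $E$ is ample and contains $\mathcal O(2)$, so it has degree at least $r+1$. If equality holds, its type is $\mathcal O(2)\oplus\mathcal O(1)^{r-1}$ and the curve is immersed. By (1.6) and (3.2), curves of degree $r+1$ pass through every point $x$, and they cannot break.

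Their tangent directions at $x$ define a finite map from the proper space of pointed curves to $\mathbb P_{r-1}$. Indeed, over a complete curve in a fibre of this map, the marked section would have self-intersection zero. But that section is contracted to $x$, so its self-intersection is negative.

Hence $\dim_\gamma\mathcal H_x\le r+1$ for such a curve $\gamma$. Lemma 3.1 gives $\dim A\ge n-r$, so $\gamma^*Q$ is trivial. The bracket $\bigwedge^2E\to Q$ therefore vanishes along $\gamma$. As $x$ was arbitrary, $E$ is integrable.

The curve $\gamma$ is free. On its general deformation $Q$ is still trivial, so all its deformations are tangent to $E$. They form a minimal family. By (A), the general leaf is $\mathbb P_r$.

By (C), $E=T_{X/Y}$ for a smooth morphism $X\to Y$. Applying (B) over a curve in $Y$ shows that $Y$ is a point.

*Case 2: $r\ge n-1$.* By (1.6), $X$ is uniruled. Choose a minimal family, of anticanonical degree $p+2$. Its members marked at a general point form a projective family of dimension $p$. The cotangent line at the marked point is ample on this family, because the tangent map is a finite morphism [Ke02].

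We claim that some member is tangent to $E$. This is clear if $r=n$. If $r=n-1$, then $E$ is defined on $X_0$ by a $1$-form with values in $-K_X-\det E$. On a member of the family, this form is a section of a line bundle of degree at most $p-1$.

Each of its first $p$ Taylor coefficients at the marked point is, where the preceding ones vanish, a section of an ample line bundle. So these coefficients have a common zero, and the corresponding member is tangent to $E$.

Thus $E$ is ample on one member, hence on the general one. By (A), either $X\simeq\mathbb P_n$, or $r=n-1$ and $X$ is generically a $\mathbb P_{n-1}$-bundle over a curve.

In the second case the fibration extends to a morphism. Let $\mathcal F$ be the foliation by its fibres. Then $\det E=\det\mathcal F(-\Delta)$ with $\Delta$ effective. Since $E$ has degree at least $n-1$ on lines, $\Delta$ restricts on a general fibre to zero or a hyperplane.

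Make a finite base change and normalize, so that the fibres of $X'\to B$ are reduced. Then $\det\mathcal F$ pulls back to $-K_{X'/B}$. The ampleness of $\det E$ now contradicts (B). ∎

**3.5 Problems.**

(1) Does (3.4) hold for locally free subsheaves of every rank?

(2) If a subbundle of $T_X$ is ample on some curve, is it ample on some rational curve tangent to it? For subsheaves this fails, by (2.5).
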